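\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Br}{\mathscr{B}}
\newcommand{\Fr}{\mathscr{F}}
\newcommand{\Nr}{\mathscr{N}}
\newcommand{\ve}{\varepsilon}
\newcommand{\bone}{\mathbf{1}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
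\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Nilpotent subgroups and Hardy inequalities]{Nilpotent subgroups and Hardy inequalities at the bottom of the spectrum of Cayley graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\subjclass[2020]{05C63, 20F69, 47A63, 60B15, 47A10}
\keywords{discrete Laplacian, Cayley graph, bottom of the spectrum, Hardy inequality, Faber--Krahn inequality, Weyl asymptotics, entropy, distortion}

\begin{abstract}
We study how fast the Dirichlet eigenvalues of finite sets can approach the bottom $\lambda_0$ of the spectrum of a non-amenable Cayley graph. We prove an analogue of Gromov's polynomial growth theorem: a large set $\Omega$ with $\lambda_1(\Omega)\leq\lambda_0+|\Omega|^{-\theta}$ has a polynomially large intersection with a coset of a virtually nilpotent subgroup. In particular, the eigenvalues of balls can converge exponentially fast only if the group has arbitrarily large finite subgroups or elements of infinite order with arbitrarily small translation length. Exponential convergence does occur, on an explicit finitely presented group. More generally, every regular rate between $|x|^{-2}$ and $e^{-|x|}$ is the critical decay in the Hardy inequality for $\Delta-\lambda_0$ on some Cayley graph. We deduce Weyl asymptotics below the essential spectrum, and we show that the inverse square Hardy inequality is unstable under a bounded change of the edge weights.
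\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Hardy inequalities turn the geometry of an infinite graph into information about its spectrum. Bonnefont and Gol\'enia \cite{BG} use them, together with a decomposition of the graph into spheres, to locate the bottom of the essential spectrum and to obtain eigenvalue asymptotics. To count eigenvalues just below the essential spectrum, one needs to know how much positivity is left in the Laplacian once the bottom of the spectrum has been subtracted. This is understood in the presence of spherical symmetry, see \cite{AK, BGG, BSV, FR}. On hyperbolic spaces and on regular trees, the remainder is of order $|x|^{-2}$. Here we consider arbitrary Cayley graphs. The bottom of the spectrum is then unknown in general, and we relate the remainder to the subgroups of the group.

Let $\Gamma$ be an infinite finitely generated group and let $\Delta$ be the Laplacian of one of its Cayley graphs. Write $\lambda_0$ for the bottom of the spectrum, $|x|$ for the word length and $B_r$ for the ball of radius $r$. For a finite set $\Omega$ with first Dirichlet eigenvalue $\lambda_1(\Omega)$, put
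\[
\ve(\Omega):=\lambda_1(\Omega)-\lambda_0>0 .
\]
We call $w:\Gamma\to[0,\infty)$ a \emph{Hardy weight} if $\Delta-\lambda_0\geq w(\cdot)$ in the sense of forms. This forces $\min_\Omega w\leq\ve(\Omega)$.

For amenable groups, $\lambda_0=0$ by Kesten's theorem \cite{Ke}, and three facts are classical. First, if $\ve(\Omega)\leq|\Omega|^{-\theta}$ for some $\theta>0$ and arbitrarily large $\Omega$, then $\Gamma$ is virtually nilpotent. This is the spectral form of Gromov's theorem, see \cite{Gr, CS, Wo}. Second, $\ve(B_r)\geq c\,r^{-2}$. Third, Hardy weights and $\ve(\Omega)$ change by bounded factors when the edge weights do. We examine these facts for non-amenable groups. The first has a counterpart for every such group, and the other two fail.

\begin{itemize}
\item If $\Omega$ is large and $\ve(\Omega)\leq|\Omega|^{-\theta}$, then $\Omega$ contains at least $\ve(\Omega)^{-1+o(1)}$ points of a single coset of a virtually nilpotent subgroup, see Theorem \ref{t:gromov}. This is our main result.
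\item One has $\ve(B_r)\geq e^{-o(r)}$, unless $\Gamma$ has finite subgroups of unbounded order or elements of infinite order with arbitrarily small translation length, see Corollary \ref{c:balls}.
\item For $d$ large, the standard Cayley graph of the torsion-free group
\begin{equation}\label{e:Gammad}
\Gamma_d:=\big\langle a_1,\dots,a_d,t_1,\dots,t_d \ \big|\ [a_i,a_j]=e,\ t_ia_it_i^{-1}=a_i^2\big\rangle
\end{equation}
satisfies $\ve(B_r)\leq Ce^{-cr}$. So it has no Hardy weight of subexponential decay. For every convex and log-concave increasing function $D$, there is a Cayley graph on which $D(|x|)^{-2}$ is the critical Hardy weight, up to constants, see Theorem \ref{t:hardy}.
\item For every $\alpha_c\in[2,\infty]$, there is a Cayley graph on which $\Delta-(1+|x|)^{-\alpha}$ has finitely many eigenvalues below $\lambda_0$ if $\alpha>\alpha_c$, and obeys a Weyl law if $\alpha<\alpha_c$, see Theorem \ref{t:weyl}.
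\item On a fixed Cayley graph, $c(1+|x|)^{-2}$ can be a Hardy weight for one choice of invariant edge weights while $\ve(B_r)$ is exponentially small for another, see Theorem \ref{t:unstable}.
\end{itemize}

When $\lambda_0=0$, a function of small energy is almost invariant under the generators, and this is how the group structure enters. When $\lambda_0>0$, no function is almost invariant under the generators. Sets with small $\ve(\Omega)$ always exist, and they are related to the generalized F\o lner sets of \.Zuk \cite{Zu}, but they come with no visible symmetry. We produce symmetries by an entropy argument. We run the Markov chain attached to the ground state of $\Omega$ and bound the information that its increments carry about its position. By Guivarc'h's transience theorem \cite{Gu}, this information is too small to separate nearby points. Two points that cannot be separated differ by an almost symmetry. These almost symmetries generate a subgroup to which the theorem of Breuillard, Green and Tao \cite{BGT} applies. Deriving almost invariance from entropy increments is an idea from \cite{KV, BDKY}. Finding almost periods among points that share a random sample is an idea of Croot and Sisask \cite{CrS}.

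Our examples build on those of Cartwright \cite{Ca1, Ca2}. He found free products on which the return probabilities are governed by a factor $\Z^d$, and showed that their polynomial correction depends on the step distribution. This phenomenon is now called spectral degeneracy, see \cite{CG, DPT}. A free factor is undistorted, so it cannot bring $\ve(B_r)$ below $r^{-2}$ in this way. We use amalgams in which $\Z^d$ is distorted. We then factorize $\Delta-\lambda_0$ exactly, along a $1$-dimensional decomposition as in \cite{BG} but with infinite spheres. The distortion is prescribed with a theorem of Olshanskii \cite{Ol, OS}. Theorem \ref{t:gromov} is a converse to this type of construction. For the amenable case, where prescribed spectral profiles are also available, see \cite{BZ}.

Section \ref{s:notation} contains the notation and the results that we quote. The entropy estimates are in Section \ref{s:entropy} and the main theorem is in Section \ref{s:gromov}. Section \ref{s:factor} gives the factorization. We apply it to Hardy inequalities in Section \ref{s:hardy} and to eigenvalue asymptotics in Section \ref{s:weyl}. Appendix \ref{s:green} contains two estimates for Green functions on $\Z^d$.

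\section{Notation}\label{s:notation}

\subsection{The Laplacian on a Cayley graph}
A \emph{weighted Cayley graph} is a pair $(\Gamma,b)$. Here $\Gamma$ is an infinite group with identity $e$, and $b:\Gamma\to[0,\infty)$ satisfies $b(s)=b(s^{-1})$ and $b(e)=0$. The support of $b$ is finite and generates $\Gamma$. The graph is \emph{simple} if $b$ takes values in $\{0,1\}$. The Laplacian acts on $\ell^2(\Gamma)$ by
\[
\Delta f(x):=\sum_{s}b(s)\big(f(x)-f(xs)\big).
\]
We work with real functions. Setting $\deg:=\sum_sb(s)$, we have $0\leq\Delta\leq2\deg$. Since $\Delta$ commutes with left translations, $\lambda_0:=\inf\sigma(\Delta)$ is also the bottom of the essential spectrum.

The distance from $x$ to $y$ is $|x^{-1}y|$. The \emph{translation length} of $g$ is $\tau(g):=\lim_n|g^n|/n$. It is invariant under conjugation and satisfies $\tau(g)\leq|g|$ and $\tau(g^j)=|j|\tau(g)$. For a measure $\sigma$ on $\Gamma$ we write $(g\sigma)(x):=\sigma(g^{-1}x)$.

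For a finite non-empty set $\Omega$, $\lambda_1(\Omega)$ is the minimum of $\langle f,\Delta f\rangle$ over unit vectors supported in $\Omega$. It is attained at a non-negative function. Such a function cannot be an eigenfunction of $\Delta$, so $\ve(\Omega)>0$.

\subsection{Results from the literature}
We use four known theorems.

\begin{theorem}[Guivarc'h \cite{Gu}, see {\cite[Theorem 7.8]{Wo}}]\label{t:guivarch}
Let $P$ be the transition operator of a symmetric, finitely supported, irreducible random walk on a non-amenable group. Then $\sum_n\|P\|^{-n}P^n(e,e)<\infty$.
\end{theorem}

\begin{theorem}[Varopoulos, Carne \cite{Car}]\label{t:carne}
Let $\Pi$ be a Markov kernel on a graph which moves by distance at most $1$ and is reversible for a positive measure $\pi$. Then
\[
\Pi^n(x,y)\leq2\sqrt{\pi(y)/\pi(x)}\,\exp\big(-\dist(x,y)^2/(2n)\big).
\]
\end{theorem}

\begin{theorem}[{Breuillard--Green--Tao \cite[Theorem 1.13]{BGT}}]\label{t:bgt}
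For every $\beta>0$ there is an integer $C_\beta$ with the following property. Let a group be generated by a finite symmetric set $\Theta\ni e$ such that $|\Theta^j|\leq j^\beta|\Theta|$ for some $j\geq C_\beta$. Then the group is virtually nilpotent, and it has a finite-by-nilpotent subgroup of index at most $C_\beta$.
\end{theorem}

\begin{theorem}[Olshanskii \cite{Ol}, see also \cite{OS}]\label{t:olsh}
Let $l:\Z\to\N$ be even and subadditive, and vanish exactly at $0$. Assume that $\#\{l\leq r\}\leq c^r$ for some $c$ and all $r\in\N$. Then there is an element $a$ of a finitely generated group such that $|a^n|\asymp l(n)$.
\end{theorem}

Two elementary bounds delimit what can happen.

\begin{lemma}\label{l:elementary}
\begin{enumerate}[{\rm a)}]
\item On every weighted Cayley graph, $\lambda_1(B_r)\geq c\,r^{-2}$ for $r\geq1$.
\item If $\Gamma$ is non-amenable, then $c\,e^{-C|x|}$ is a Hardy weight for some $c,C>0$.
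\end{enumerate}
\end{lemma}

\begin{proof}
Let $r$ be an integer, $\supp f\subset B_r$ and $|g|=2r+1$. Then $f$ and $f(\cdot\,g)$ have disjoint supports. Hence $2\|f\|^2=\|f-f(\cdot\,g)\|^2\leq Cr^2\langle f,\Delta f\rangle$, which gives a).

By Theorem \ref{t:guivarch}, $\langle\delta_x,(\Delta-\lambda)^{-1}\delta_x\rangle$ stays bounded as $\lambda\uparrow\lambda_0$. The Cauchy--Schwarz inequality gives $f(x)^2\leq C\langle f,(\Delta-\lambda_0)f\rangle$ for all $x$. So every summable non-negative function is a multiple of a Hardy weight, which gives b).
\end{proof}

\subsection{Entropy}
For random variables with finitely many values, $\Ent(X\mid Y)$ is the conditional entropy and $\Inf(X;X'\mid Y)$ is the conditional mutual information. We write $\KL(\mu\,\|\,\nu)$ for the relative entropy. Recall that $\Inf(X;X'\mid Y)$ is the mean relative entropy of the law of $X'$ given $(X,Y)$ with respect to its law given $Y$. We use the chain rule, the data processing inequality and Pinsker's inequality $\|\mu-\nu\|_1^2\leq2\,\KL(\mu\,\|\,\nu)$, see \cite{CT}.

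\section{The ground state Markov chain and its entropy}\label{s:entropy}

\subsection{Construction of the chain}
Fix a finite set $\Omega$ and write $\ve:=\ve(\Omega)$. Let $\varphi\geq0$ be a unit vector realizing $\lambda_1(\Omega)$. Replacing $\Omega$ by $\supp\varphi$ does not change $\ve$, so we assume that $\varphi>0$ on $\Omega$. Set
\[
P:=1-\frac{\Delta}{2\deg},\qquad\rho:=\|P\|,\qquad q_n(x):=\rho^{-n}P^n(e,x).
\]
The operator $P$ is the transition operator of a lazy random walk, and its spectrum lies in $[0,\rho]$. Thus $q_n(e)$ is non-increasing. If $\Gamma$ is non-amenable, Theorem \ref{t:guivarch} gives
\begin{equation}\label{e:return}
q_n(e)\leq C/n .
\end{equation}

The restriction of $P$ to $\Omega$ has top eigenvalue $\rho_\Omega=\rho-\ve/(2\deg)\geq1/2$, so $\rho/\rho_\Omega\leq e^{\ve/\deg}$. The Markov kernel
\[
\Pi(x,y):=\frac{P(x,y)\varphi(y)}{\rho_\Omega\,\varphi(x)},\qquad x,y\in\Omega,
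\]
is reversible for $\varphi^2$, and
\begin{equation}\label{e:domination}
\Pi^n(x,y)\leq e^{n\ve/\deg}\,q_n(x^{-1}y)\,\frac{\varphi(y)}{\varphi(x)} .
\end{equation}
Let $(X_n)_{n\in\Z}$ be the stationary chain with this kernel and put $s(n):=\Ent(X_n\mid X_0)$. We have $s(0)=0$ and $s(n)\leq\log|\Omega|$. The increment $s(n+1)-s(n)=\Inf(X_1;X_{n+1}\mid X_0)$ is non-negative, and it is non-increasing by data processing. Therefore
\begin{equation}\label{e:concave}
0\leq s(n+m)-s(n)\leq\frac mn\log|\Omega| .
\end{equation}

\subsection{Information carried by the increments}
Fix $n\geq1$ and set
\[
W_j:=X_{(j-1)n}^{-1}X_{jn},\qquad Y_k:=(W_1,\dots,W_k),
\]
with $Y_0$ constant. The variable $Y_k$ is the trajectory, sampled every $n$ steps and seen up to left translation.

\begin{lemma}\label{l:information}
For $k\geq1$ and $t:=kn$,
\[
\Inf(X_0;Y_k)\leq s(t)+\log q_{2t}(e)+\frac{2t\ve}{\deg}.
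\]
\end{lemma}

\begin{proof}
Since $\sum_xq_t(x)^2=q_{2t}(e)$, the formula
\[
R(w_1,\dots,w_k):=\frac{q_n(w_1)\cdots q_n(w_k)\,q_t(w_1\cdots w_k)}{q_{2t}(e)}
\]
defines a probability measure on $\Gamma^k$. Let $p(\cdot\mid x)$ be the law of $Y_k$ given $X_0=x$. The relative entropy of the law of $Y_k$ with respect to $R$ is non-negative, so
\[
\Inf(X_0;Y_k)\leq\E\log\frac{p(Y_k\mid X_0)}{R(Y_k)} .
\]
By \eqref{e:domination},
\begin{align*}
p(Y_k\mid X_0)&\leq e^{t\ve/\deg}\,q_n(W_1)\cdots q_n(W_k)\,\frac{\varphi(X_t)}{\varphi(X_0)},\\
q_t(W_1\cdots W_k)&\geq e^{-t\ve/\deg}\,\Pi^t(X_0,X_t)\,\frac{\varphi(X_0)}{\varphi(X_t)} .
\end{align*}
It remains to use $\E\log\varphi(X_t)=\E\log\varphi(X_0)$ and $-\E\log\Pi^t(X_0,X_t)=s(t)$.
\end{proof}

\subsection{Almost invariant measures}
We now use three time scales $m\leq n\leq t$. The increments up to time $t$ predict the shape of the $n$-step distribution. That distribution hardly changes when the starting point moves by $m$ steps. Yet many starting points remain possible.

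\begin{proposition}\label{p:symmetries}
Let $m,k\geq1$ be integers, $t:=k^2m$, and $\delta,r>0$. There are a non-empty set $E\subset\Omega$ with $\diam E\leq2r$ and a probability measure $\sigma$ on $\Omega$ such that
\begin{equation}\label{e:invariance}
\|g\sigma-\sigma\|_1\leq2\delta\qquad\text{for all }g\in EE^{-1},
\end{equation}
and
\begin{equation}\label{e:size}
\begin{split}
\log(2|E|)\geq{}&-\log q_{2t}(e)-\big(s(t)-s(m)\big)\\
&-\frac{2t\ve}{\deg}-\Big(\frac8{k\delta^2}+\frac{2m}{r^2}\Big)\log^2(2|\Omega|).
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
Take $n:=km$ in the definition of $W_j$ and $Y_j$. Put $\mu_x:=\Pi^n(x,\cdot)$ and $\sigma_u:=\Pi^{n+m}(u,\cdot)$.

\emph{Step 1: prediction.} The sequence $\Ent(X_0\mid Y_j)$ is non-increasing and lies in $[0,\log|\Omega|]$. So there is $j<k$ with
\[
\Ent(X_0\mid Y_j)-\Ent(X_0\mid Y_{j+1})\leq k^{-1}\log|\Omega| .
\]
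Set $Y:=Y_j$. Given $W_0$, the variables $X_{-n}$ and $X_0$ determine each other. By stationarity,
\[
\Ent(X_0\mid W_0,Y)=\Ent(X_{-n}\mid W_0,\dots,W_j)=\Ent(X_0\mid Y_{j+1}).
\]
Hence $\Inf(X_0;W_0\mid Y)\leq k^{-1}\log|\Omega|$. By the Markov property and reversibility, the law of $W_0^{-1}=X_0^{-1}X_{-n}$ given $(X_0,Y)$ is $X_0^{-1}\mu_{X_0}$. Let $\nu_y$ be its law given $Y=y$. Pinsker's inequality yields
\[
\E\|\mu_{X_0}-X_0\nu_Y\|_1^2\leq2k^{-1}\log|\Omega| .
\]

\emph{Step 2: change of the starting point.} Set $U:=X_{-m}$. By \eqref{e:concave},
\[
\E\,\KL(\mu_{X_0}\,\|\,\sigma_U)=\Inf(X_0;X_n\mid U)=s(n+m)-s(n)\leq k^{-1}\log|\Omega| .
\]
With Pinsker's inequality and Step 1, we obtain
\begin{equation}\label{e:close}
\E\|X_0\nu_Y-\sigma_U\|_1^2\leq8k^{-1}\log|\Omega| .
\end{equation}
Next, apply Theorem \ref{t:carne} to $\Pi^m(U,X_0)$, and take logarithms and expectations. This gives
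\begin{equation}\label{e:near}
\E\,|U^{-1}X_0|^2\leq2m\big(s(m)+\log2\big)\leq2m\log(2|\Omega|).
\end{equation}

\emph{Step 3: counting.} For each value $(u,y)$ of $(U,Y)$, define
\[
E(u,y):=\{x\in\Omega:\ \|x\nu_y-\sigma_u\|_1\leq\delta,\ |u^{-1}x|\leq r\}.
\]
Let $E=E(u,y)$ be a largest one of these sets and let $\sigma:=\sigma_u$. If they are all empty, let $E$ be any single point and $\sigma$ any probability measure on $\Omega$. Clearly $\diam E\leq2r$. For distinct $x,x'\in E$, both $x^{-1}\sigma$ and $x'^{-1}\sigma$ are within $\delta$ of $\nu_y$. This gives \eqref{e:invariance}.

By \eqref{e:close}, \eqref{e:near} and Markov's inequality,
\[
\gamma:=\PR\big(X_0\notin E(U,Y)\big)\leq\Big(\frac8{k\delta^2}+\frac{2m}{r^2}\Big)\log(2|\Omega|).
\]
Conditioning on the indicator of this event, we get
\[
\Ent(X_0\mid U,Y)\leq\log2+\log|E|+\gamma\log|\Omega| .
\]
On the other hand, $U$ and $Y$ are independent given $X_0$. Thus
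\[
\Inf(X_0;Y\mid U)\leq\Inf\big((U,X_0);Y\big)=\Inf(X_0;Y)\leq\Inf(X_0;Y_k),
\]
and so $\Ent(X_0\mid U,Y)\geq s(m)-\Inf(X_0;Y_k)$. Lemma \ref{l:information} now gives \eqref{e:size}.
\end{proof}

\section{A Gromov type theorem for the bottom of the spectrum}\label{s:gromov}

\subsection{Dirichlet eigenvalues and nilpotent subgroups}
Here is the main result.

\begin{theorem}\label{t:gromov}
Let $(\Gamma,b)$ be a weighted Cayley graph with $\Gamma$ non-amenable. Let $\theta>0$ and $\eta\in(0,1)$. There are $\kappa=\kappa(\theta,\eta)>0$ and $\ve_0>0$ with the following property. If a finite set $\Omega$ satisfies
\[
\ve:=\lambda_1(\Omega)-\lambda_0\leq\min\big(\ve_0,|\Omega|^{-\theta}\big),
\]
then there are a finitely generated virtually nilpotent subgroup $N$ of $\Gamma$ and a point $x\in\Omega$ such that:
\begin{enumerate}[{\rm a)}]
\item $\#\{g\in N:\ xg\in\Omega,\ |g|\leq\ve^{-1/2}\}\geq\ve^{-1+\eta}$;
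\item either $N$ is finite, or it contains an element $g$ of infinite order with $\tau(g)\leq\ve^\kappa\diam\Omega$.
\end{enumerate}
\end{theorem}

\begin{proof}
We may shrink $\Omega$ to the support of its ground state. Put $L:=\log(1/\ve)$, so that $\log|\Omega|\leq L/\theta$. All estimates below are for $\ve$ small, uniformly in $\Omega$.

We first choose a range of times over which the entropy grows little. Set
\[
i_*:=\Big\lceil\frac4{\eta\theta}\Big\rceil,\qquad\kappa:=\frac\eta{64\,i_*},\qquad k:=\lfloor\ve^{-8\kappa}\rfloor,\qquad m_i:=\lceil\ve^{-1+\eta/2}\rceil\,k^{2i}.
\]
For $0\leq i\leq i_*$ we have $\ve^{-1+\eta/2}\leq m_i\leq2\ve^{-1+\eta/4}$. Since $s$ is non-decreasing and bounded by $L/\theta$, some $i<i_*$ satisfies $s(m_{i+1})-s(m_i)\leq\eta L/4$. We apply Proposition \ref{p:symmetries} with
\[
m:=m_i,\qquad t=m_{i+1},\qquad\delta:=k^{-1/4},\qquad r:=\tfrac12\ve^{-1/2}.
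\]
The second line of \eqref{e:size} is $O\big((k^{-1/2}+\ve^{\eta/4})L^2\big)=o(1)$. Using \eqref{e:return}, we obtain
\[
\log|E|\geq(1-\eta/2)L-\eta L/4-O(1)\geq(1-\eta)L .
\]

The set $\Theta:=EE^{-1}$ is symmetric and contains $e$. Let $j:=\lfloor1/(2\delta)\rfloor$, so that $j\sim\ve^{-2\kappa}/2$. By \eqref{e:invariance} and the triangle inequality, every $g\in\Theta^j$ satisfies $\|g\sigma-\sigma\|_1\leq1$, and hence $(g\sigma)(\Omega)\geq1/2$. Since $\sigma$ is supported in $\Omega$ and $\sum_{g\in\Gamma}(g\sigma)(\Omega)=|\Omega|$, we get
\begin{equation}\label{e:growth}
\Theta^j\subset\Omega\Omega^{-1}\qquad\text{and}\qquad|\Theta^j|\leq2|\Omega|\leq j^\beta,\quad\text{where }\beta:=\frac1{\kappa\theta}.
\end{equation}
By Theorem \ref{t:bgt}, the group $\langle\Theta\rangle$ is virtually nilpotent. Fix $x\in E$ and set $N:=x^{-1}\langle\Theta\rangle x$. Then $x^{-1}E\subset N$, and $\diam E\leq\ve^{-1/2}$. This proves a).

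For b), let $G_1$ be a finite-by-nilpotent subgroup of $\langle\Theta\rangle$ of index at most $C_\beta$. By Schreier's lemma, $G_1$ is generated by its intersection with $\Theta^{2C_\beta}$. A nilpotent group generated by finitely many elements of finite order is finite. So, if $N$ is infinite, some $g\in\Theta^{2C_\beta}$ has infinite order. Let $j':=\lfloor j/(2C_\beta)\rfloor\geq\ve^{-\kappa}$. By \eqref{e:growth}, $g^{j'}=yy'^{-1}$ with $y,y'\in\Omega$. This element is conjugate to $y'^{-1}y$, so $j'\tau(g)\leq\diam\Omega$. The element $x^{-1}gx$ has the required properties.
\end{proof}

\subsection{Groups without distortion}
The theorem gives lower bounds on eigenvalues under purely algebraic assumptions.

\begin{corollary}\label{c:balls}
Let $\Gamma$ be non-amenable. Assume that its finite subgroups have bounded order, and that $\tau(g)\geq\tau_0>0$ for all $g$ of infinite order. Then, on every weighted Cayley graph of $\Gamma$:
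\begin{enumerate}[{\rm a)}]
\item $\lambda_1(B_r)\geq\lambda_0+e^{-o(r)}$ as $r\to\infty$;
\item if moreover $\Gamma$ does not contain $\Z^2$, then $\lambda_1(\Omega)\geq\lambda_0+|\Omega|^{-o(1)}$ as $|\Omega|\to\infty$.
\end{enumerate}
\end{corollary}

\begin{proof}
Suppose that $\ve(B_r)\leq e^{-cr}$ for some $c>0$ and arbitrarily large $r$. As $|B_r|\leq e^{Cr}$, Theorem \ref{t:gromov} applies with $\theta=c/C$ and $\eta=1/4$. For large $r$, the group $N$ has too many elements to be finite. So $\tau_0\leq2re^{-\kappa cr}$, which is absurd. This proves a).

Suppose now that $\ve(\Omega)\leq|\Omega|^{-\theta}$ for some $\theta>0$ and arbitrarily large $\Omega$, and take again $\eta=1/4$. The group $N$ is infinite and does not contain $\Z^2$, so it is virtually cyclic. Hence it has a subgroup $N_0$ of index at most $2$ which is an extension of $\Z$ by a finite normal subgroup $F$. Let $g\in N_0$ project onto a generator of $\Z$. Every element of $g^jF$ has translation length $|j|\tau(g)\geq|j|\tau_0$. For $R\geq1$ it follows that
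\[
|N\cap B_R|\leq2|N_0\cap B_{2R}|\leq2|F|(1+4R/\tau_0)\leq CR,
\]
with $C$ independent of $\Omega$. For $R=\ve^{-1/2}$ this contradicts Theorem \ref{t:gromov} a).
\end{proof}

\begin{example}
The assumptions on finite subgroups and translation lengths pass to finitely generated subgroups. They hold for groups acting properly and cocompactly on a CAT(0) space \cite[Chapters II.2 and II.6]{BH} and for $\mathrm{Out}(F_n)$ \cite{Al}. Part b) applies to the free Burnside groups of rank at least $2$ and large odd exponent. These are non-amenable and their finite subgroups are cyclic \cite{Ad1, Ad2}.
\end{example}

\begin{remark}
The bounds of Corollary \ref{c:balls} are probably far from sharp for these groups. We do not know whether its assumptions imply $\ve(B_r)\geq c\,r^{-2}$, or the existence of a Hardy weight of subexponential decay. Theorem \ref{t:hardy} shows that the assumption on translation lengths cannot be removed from a).
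\end{remark}

\section{Factorization of the Laplacian on a star of groups}\label{s:factor}

\subsection{The groups and their 1-dimensional decomposition}

\begin{definition}\label{d:star}
Let $M\geq1$. An \emph{$M$-arm} is a triple $(K,a,b)$, where $K$ is a group, $a\in K$, and $b:K\to[0,\infty)$ is symmetric and finitely supported, such that:
\begin{enumerate}[{\rm a)}]
\item $b$ vanishes on $\langle a\rangle$, $\sum_tb(t)\leq M$, and $\{a\}\cup\supp b$ generates $K$;
\item there is a homomorphism $\pi:K\to\mathrm{GL}_2(\R)$ with $\pi(a)=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $\|\pi(t)\|\leq M$ for $t\in\supp b$.
\end{enumerate}
Here $\|\cdot\|$ is the operator norm on $(\R^2,|\cdot|_\infty)$, so that $\|\pi(a^n)\|=1+|n|$. The \emph{star} of $d$ arms $(K_i,a_i,b_i)$ is the weighted Cayley graph
\[
\Gamma:=(K_1*\dots*K_d)\big/\big\langle\!\big\langle[a_i,a_j],\ 1\leq i,j\leq d\big\rangle\!\big\rangle,\qquad b:=\sum_{i=1}^d\big(b_i+\delta_{a_i}+\delta_{a_i^{-1}}\big).
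\]
\end{definition}

The group $\Gamma$ is obtained from $Z:=\langle a_1,\dots,a_d\rangle\cong\Z^d$ by amalgamating each $K_i$ along $\langle a_i\rangle$. For $z\in Z$, the symbols $|z|_1$ and $|z|_\infty$ denote the usual norms on $\Z^d$. We set
\[
\Delta_Zf(x):=\sum_{i=1}^d\big(2f(x)-f(xa_i)-f(xa_i^{-1})\big).
\]
This is the direct sum of the lattice Laplacians of the cosets $xZ$.

Call \emph{lines} the cosets $x\langle a_i\rangle$. Each point lies on $d$ lines. By Bass--Serre theory \cite{Se}, the cosets $xZ$ and $xK_i$ are the vertices of a tree, in which the line $x\langle a_i\rangle$ joins $xZ$ to $xK_i$. We root this tree at $Z$. Grouping the cosets of $Z$ by their distance to the root gives a $1$-dimensional decomposition of $\Gamma$. Every coset $xZ\neq Z$ has one \emph{entry line}, namely the edge leading to the root. All other lines are \emph{exit lines}. To an exit line $\ell=x\langle a_i\rangle$ we attach the \emph{block}
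\[
\Br(\ell):=xK_iZ\setminus xZ .
\]
The blocks partition $\Gamma\setminus Z$. Every coset $xK_i$ consists of exactly one exit line $\ell$ and of the entry lines of the cosets of $Z$ that form $\Br(\ell)$.

Fix an integer $p\geq1$. A function $\omega:\Gamma\to(0,\infty)$ is \emph{admissible} if
\[
\omega(xz)\leq(1+|z|_1)^p\,\omega(x)\quad\text{and}\quad\omega(xt)\leq M\omega(x)
\]
for all $x\in\Gamma$, $z\in Z$ and $t\in\bigcup_i\supp b_i$. The aim of this section is the following result.

\begin{theorem}\label{t:factor}
Given $p$ and $M$, there is $d_0\geq3$ such that, on every star of $d\geq d_0$ $M$-arms,
\[
\Delta-\lambda_0=(1-T)^*\Mc\,(1-T)
\]
for some bounded operators $\Mc$ and $T$ with the following properties.
\begin{enumerate}[{\rm a)}]
\item $\Mc\geq\frac12\Delta_Z$, and $\langle u,\Mc u\rangle\leq2\langle u,\Delta_Zu\rangle$ if $\supp u\subset Z$.
\item For all $f\in\ell^2(\Gamma)$, the function $Tf$ vanishes on $Z$, and $\|\omega Tf\|\leq\frac12\|\omega f\|$ for every admissible $\omega$.
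\end{enumerate}
\end{theorem}

Until the end of this section, $C$ depends only on $p$ and $M$, and $d$ is large in terms of $p$ and $M$.

\subsection{The effective Laplacian on a block}
For an even function $u\in\ell^1(\Z)$, put
\[
u^{(i)}f(x):=\sum_nu(n)f(xa_i^n),\qquad\|u\|_*:=\sum_n|u(n)|(1+|n|)^{2p}.
\]
Let $\Fr$ be the set of $d$-tuples $F=(F_1,\dots,F_d)$ of even non-negative functions with $\|F_i\|_*\leq1$. It is convex and compact in $\ell^1(\Z)^d$. The function $F_i$ will account for the excursions through the arm $K_i$. With $|F_i|:=\sum_nF_i(n)$, set
\[
\Lc:=\Delta_Z+\sum_{i=1}^d\big(|F_i|-F_i^{(i)}\big).
\]
The Fourier transform and the inequality $1-\cos n\vartheta\leq n^2(1-\cos\vartheta)$ give
\begin{equation}\label{e:LZ}
\Delta_Z\leq\Lc\leq2\Delta_Z .
\end{equation}
On $Z$, the operator $-\Lc$ generates a continuous time random walk. Let $G$ be its Green function and $g_i(n):=G(a_i^n)$. We also write $G$ for the convolution by $G$ on each coset of $Z$. The next lemma is proved in Appendix \ref{s:green}.

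\begin{lemma}\label{l:green}
Fix $i$ and write the points of $Z$ as $(n,y)\in\Z\times\Z^{d-1}$, where $n$ is the $i$-th coordinate. For $F\in\Fr$,
\[
\|g_i\|_*\leq\frac Cd\qquad\text{and}\qquad\sum_y\Big(\sum_nG(n,y)\,(1+|n|+|y|_1)^p\Big)^2\leq\frac{C^2}{d^2}.
\]
Moreover, $F\mapsto g_i$ is continuous from $\Fr$ to $\ell^1(\Z)$.
\end{lemma}

Consider the block $\Br_i:=K_iZ\setminus Z$ and the union $K_i':=K_i\setminus\langle a_i\rangle$ of its entry lines. Let $J_i:\ell^2(K_i')\to\ell^2(\Br_i)$ be the inclusion. On $\ell^2(\langle a_i\rangle)\oplus\ell^2(K_i')$, the operator $\mathcal A_if(x):=\sum_tb_i(t)f(xt)$ has the form
\[
\mathcal A_i=\begin{pmatrix}0&B_i^*\\B_i&A_i\end{pmatrix}.
\]
By Lemma \ref{l:green} and Young's inequality along the lines in direction $i$, we have
\begin{equation}\label{e:GJ}
\|\omega\,GJ_iv\|\leq\frac Cd\,\|\omega v\|
\end{equation}
for every admissible $\omega$. In particular $GJ_i$ is bounded. It satisfies $\Lc GJ_i=J_i$ and $J_i^*GJ_i=g_i^{(i)}$. We define
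\[
Q_i:=A_i-F_i^{(i)},\qquad\Mc_i:=\Lc-J_iQ_iJ_i^*,\qquad T_i:=GJ_i\sum_{k\geq0}\big(Q_i\,g_i^{(i)}\big)^kB_i .
\]
Here $Q_i$ acts on $\ell^2(K_i')$, $\Mc_i$ acts on $\ell^2(\Br_i)$, and $T_i$ maps $\ell^2(\langle a_i\rangle)$ to $\ell^2(\Br_i)$. All three commute with the left translation by $a_i$.

\begin{lemma}\label{l:block}
For every $F\in\Fr$ and every $i$:
\begin{enumerate}[{\rm a)}]
\item $\|\omega T_iv\|\leq(C/d)\|\omega v\|$ for every admissible $\omega$;
\item $\Mc_iT_i=J_iB_i$ and $\Mc_i\geq\frac12\Lc$;
\item $T_i$ preserves positivity.
\end{enumerate}
\end{lemma}

\begin{proof}
For the norm $v\mapsto\|\omega v\|$, the operators $A_i$ and $B_i$ have norm at most $M^2$, and $u^{(i)}$ has norm at most $\|u\|_*$. The same bounds hold when the matrix entries are replaced by their absolute values. So the series defining $T_i$ converges, and a) follows from \eqref{e:GJ}.

We have $\Mc_iGJ_i=J_i\big(1-Q_ig_i^{(i)}\big)$, which gives the identity in b). Next,
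\[
\langle v,J_i^*f\rangle^2=\langle\Lc GJ_iv,f\rangle^2\leq\langle v,g_i^{(i)}v\rangle\,\langle f,\Lc f\rangle .
\]
Hence $\|J_i^*f\|^2\leq(C/d)\langle f,\Lc f\rangle$. As $\|Q_i\|\leq M+1$, the inequality in b) follows.

For c), note that the off-diagonal entries of $\Mc_i$ are non-positive. Indeed, off the diagonal, $J_iF_i^{(i)}J_i^*$ only cancels the entries of $-F_i^{(i)}$ on the entry lines. Let $v\geq0$ and write $f:=T_iv=f_+-f_-$. Then $\Mc_if=J_iB_iv\geq0$, so
\[
0\leq\langle f_-,\Mc_if\rangle\leq-\langle f_-,\Mc_if_-\rangle\leq-\tfrac12\langle f_-,\Delta_Zf_-\rangle .
\]
Since $\Delta_Z$ is injective on $\ell^2$, we get $f_-=0$.
\end{proof}

\begin{lemma}\label{l:fixed}
There is $F\in\Fr$ such that $B_i^*J_i^*T_i=F_i^{(i)}$ on $\ell^2(\langle a_i\rangle)$ for every $i$.
\end{lemma}

\begin{proof}
For any $F\in\Fr$, the operator
\begin{equation}\label{e:series}
B_i^*J_i^*T_i=\sum_{k\geq0}B_i^*\,g_i^{(i)}\big(Q_i\,g_i^{(i)}\big)^kB_i
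\end{equation}
is symmetric, preserves positivity and commutes with translations. So it is the convolution by an even non-negative function $\Phi_i(F)$.

The function $\nu(x):=\max(\|\pi_i(x)\|,\|\pi_i(x^{-1})\|)$ on $K_i$ is symmetric and submultiplicative. For a matrix $X$ indexed by subsets of $K_i$, let $\|X\|_*$ be the supremum of the row sums and column sums of $|X(x,y)|\,\nu(x^{-1}y)^{2p}$. This norm is submultiplicative. We have $\|u^{(i)}\|_*=\|u\|_*$, because $\nu(a_i^n)=1+|n|$. We also have $\|A_i\|_*,\|B_i\|_*\leq M^{2p+1}$. Thus \eqref{e:series} and Lemma \ref{l:green} give $\|\Phi_i(F)\|_*\leq C/d\leq1$, and $\Phi$ maps $\Fr$ to itself.

The series \eqref{e:series} converges in $\ell^1(\Z)$, uniformly in $F$. Each of its terms is continuous in $F$ by Lemma \ref{l:green}. So $\Phi$ is continuous, and Schauder's theorem provides a fixed point.
\end{proof}

\subsection{Proof of the factorization}

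\begin{proof}[Proof of Theorem \ref{t:factor}]
Take $F$ from Lemma \ref{l:fixed}. For an exit line $\ell=x\langle a_i\rangle$, transport $\Mc_i$, $T_i$, $J_i$ and $B_i$ by the left translation by $x$. The resulting operators $\Mc_\ell$, $T_\ell$, $J_\ell$ and $B_\ell$ do not depend on $x\in\ell$. Let $\Mc$ be the direct sum of $\Lc$ on $\ell^2(Z)$ and of the $\Mc_\ell$. Set $Tf:=0$ on $Z$ and $Tf:=T_\ell(f|_\ell)$ on $\Br(\ell)$.

Property a) follows from \eqref{e:LZ} and Lemma \ref{l:block} b). Left translates of admissible functions are admissible, and each point lies on at most $d$ exit lines. Therefore
\[
\|\omega Tf\|^2\leq\frac{C^2}{d^2}\sum_\ell\|\omega f|_\ell\|^2\leq\frac{C^2}d\,\|\omega f\|^2,
\]
which gives b).

By Lemmas \ref{l:block} and \ref{l:fixed}, $T_i^*\Mc_iT_i=F_i^{(i)}$. So the block $\Br=\Br(\ell)$ of an exit line $\ell=x\langle a_i\rangle$ contributes to $\langle(1-T)f,\Mc(1-T)f\rangle$ the amount
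\begin{multline*}
\langle f|_\Br,\Mc_\ell f|_\Br\rangle-2\langle f|_\Br,J_\ell B_\ell f|_\ell\rangle+\langle f|_\ell,F_i^{(i)}f|_\ell\rangle\\
=\langle f|_\Br,\Lc f|_\Br\rangle+\big\langle f|_{xK_i},\big(F_i^{(i)}-\mathcal A_i\big)f|_{xK_i}\big\rangle .
\end{multline*}
We add these amounts and the contribution of $Z$. Each coset of each $K_i$ appears exactly once. Hence
\[
(1-T)^*\Mc(1-T)=\Lc+\sum_i\big(F_i^{(i)}-\mathcal A_i\big)=\Delta-\lambda,
\]
where $\lambda:=\sum_i\big(\sum_tb_i(t)-|F_i|\big)$. Since $\Mc\geq0$, we have $\lambda\leq\lambda_0$.

Conversely, let $u$ be supported in $Z$ and put $f:=(1-T)^{-1}u$. Then $f=u$ on $Z$, and
\begin{equation}\label{e:extension}
\langle f,(\Delta-\lambda)f\rangle=\langle u,\Mc u\rangle\leq2\langle u,\Delta_Zu\rangle .
\end{equation}
The spectrum of the Laplacian of $\Z^d$ contains $0$, so $\lambda=\lambda_0$.
\end{proof}

\begin{remark}\label{r:nonamenable}
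We have seen that $|F_i|\leq C/d$. If every $b_i$ is a non-zero indicator function, then $\lambda_0\geq d-C>0$, and $\Gamma$ is non-amenable.
\end{remark}

\section{Hardy inequalities with prescribed decay}\label{s:hardy}

\subsection{From distortion to Hardy weights}
A \emph{rate} is a strictly increasing, convex and log-concave function $D:[0,\infty)\to[1,\infty)$ with $D(0)=1$. Examples are $(1+r)^\beta$ for $\beta\geq1$, $e^r$, and $\exp((r+r_0)^\beta-r_0^\beta)$ for $0<\beta<1$ and $r_0$ large. Log-concavity gives
\begin{equation}\label{e:submult}
D(r+r')\leq D(r)D(r')\qquad\text{and}\qquad D(\alpha r)\leq D(r)^\alpha\quad\text{for }\alpha\geq1 .
\end{equation}

\begin{proposition}\label{p:transfer}
Let $D$ be a rate and $\Lambda\geq1$ an integer. Let $p\geq2\Lambda^2$ and $M\geq D(2\Lambda)$, and consider a star of $d\geq d_0(p,M)$ $M$-arms.
\begin{enumerate}[{\rm a)}]
\item Let $[\,\cdot\,]:\Gamma\to\N$ be symmetric and subadditive, with $[x]\leq|x|$. Assume that
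\[
D([z]/\Lambda)\leq1+|z|_\infty\leq D(\Lambda[z])\qquad\text{for all }z\in Z .
\]
Then $c\,D(2\Lambda|x|)^{-2}$ is a Hardy weight for some $c>0$.
\item Assume that $D(\delta|z|)\leq1+|z|_\infty$ for some $\delta\in(0,1]$ and all $z\in Z$. Then $\ve(B_r)\leq C\,D(\delta r/2)^{-2}$ for some $C$ and all $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
Constants may now depend on $d$.

For a), set $\omega(x):=1/D(2\Lambda[x])$. By \eqref{e:submult}, $\omega(xy)\leq D(2\Lambda[y])\,\omega(x)$. The factor is at most $(1+|y|_\infty)^{2\Lambda^2}$ if $y\in Z$, and at most $M$ if $y$ is a generator. So $\omega$ is admissible. In each coset of $Z$, choose a point $x_0$ which minimizes $[\,\cdot\,]$. If $x=x_0z$ with $z\in Z$, then $[z]\leq2[x]$, and hence $\omega(x)\leq(1+|z|_\infty)^{-1}$. The Hardy inequality of $\Z^d$, $d\geq3$, see e.g.\ \cite{KPP}, applied in each coset, gives $\langle u,\Delta_Zu\rangle\geq c\|\omega u\|^2$. By Theorem \ref{t:factor},
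\[
\langle f,(\Delta-\lambda_0)f\rangle\geq\frac c2\,\|\omega(1-T)f\|^2\geq\frac c8\,\|\omega f\|^2 .
\]
Finally, $\omega(x)\geq1/D(2\Lambda|x|)$.

For b), let $R:=D(\delta r/2)$ and $\Sigma:=\{z\in Z:1+|z|_\infty\leq R\}$. By assumption $\Sigma\subset B_{r/2}$. Choose a unit vector $u$ supported in the cube $\Sigma$ with $\langle u,\Delta_Zu\rangle\leq CR^{-2}$, and set $f:=\sum_{k\geq0}T^ku$. By \eqref{e:extension}, $\langle f,(\Delta-\lambda_0)f\rangle\leq CR^{-2}$.

The function $\omega(x):=D(\delta\dist(x,\Sigma))$ satisfies $\omega(xy)\leq D(\delta|y|)\,\omega(x)$, so it is admissible. It equals $1$ on $\Sigma$, and thus $\|\omega f\|\leq2$. Outside $B_r$ we have $\omega\geq R$. Therefore $f_r:=f\bone_{B_r}$ satisfies $\|f-f_r\|\leq2/R$, and
\[
\langle f_r,(\Delta-\lambda_0)f_r\rangle^{1/2}\leq\langle f,(\Delta-\lambda_0)f\rangle^{1/2}+\sqrt{2\deg}\,\|f-f_r\|\leq C/R .
\]
Since $f_r=u$ on $Z$, we have $\|f_r\|\geq1$. This proves b).
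\end{proof}

\begin{theorem}\label{t:hardy}
For every rate $D$, there are a simple Cayley graph of a non-amenable group and constants $c,C>0$ such that
\begin{equation}\label{e:twosided}
\Delta-\lambda_0\geq\frac c{D(C|\cdot|)^2}\qquad\text{and}\qquad\lambda_1(B_r)-\lambda_0\leq\frac C{D(cr)^2}\quad\text{for all }r .
\end{equation}
In particular, every non-increasing radial Hardy weight is at most $C\,D(c|x|)^{-2}$. For $D(r)=e^r$, one can take the group $\Gamma_d$ of \eqref{e:Gammad} with its standard generators, for any large $d$.
\end{theorem}

\begin{proof}
The function $n\mapsto D^{-1}(1+n)$ is increasing and concave, and it vanishes at $0$. So $l(n):=\lceil D^{-1}(1+|n|)\rceil$ is subadditive. By \eqref{e:submult}, $1+|n|\leq D(1)^{l(n)}$. Theorem \ref{t:olsh} provides a finitely generated group $K^0$ and $a'\in K^0$ with $|a'^{\,n}|\asymp l(n)$.

In the group $\mathrm{BS}:=\langle a'',t\mid ta''t^{-1}=a''^{\,2}\rangle$ one has $|a''^{\,n}|\asymp\log(1+|n|)$. This group has the representation $a''\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$, $t\mapsto\left(\begin{smallmatrix}2&0\\0&1\end{smallmatrix}\right)$. Set $K:=K^0\times\mathrm{BS}$ and $a:=(a',a'')$. Choose a finite symmetric set $S\subset K\setminus\langle a\rangle$ which generates $K$ together with $a$. If $D(r)=e^r$, take instead $K:=\mathrm{BS}$, $a:=a''$ and $S:=\{t^{\pm1}\}$.

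In both cases, the word length of $K$ for $S\cup\{a^{\pm1}\}$ satisfies $|a^n|_K\asymp D^{-1}(1+|n|)$. So there is an integer $\Lambda$ with
\begin{equation}\label{e:distortion}
D(|a^n|_K/\Lambda)\leq1+|n|\leq D(\Lambda|a^n|_K)\qquad\text{for all }n\in\Z .
\end{equation}
Choose $M\geq D(2\Lambda)$ such that $(K,a,\bone_S)$ is an $M$-arm, and set $p:=2\Lambda^2$. Let $\Gamma$ be the star of $d$ copies of this arm, with $d$ large. It is simple, and it is non-amenable by Remark \ref{r:nonamenable}.

Let $\chi_i:\Gamma\to K_i$ be the retraction which kills the other arms. By \eqref{e:distortion}, the function $[x]:=\max_i|\chi_i(x)|_K$ satisfies the assumption of Proposition \ref{p:transfer} a). Since $|z|\leq d\,[z]$ for $z\in Z$, the assumption of b) holds with $\delta:=1/(\Lambda d)$. This gives \eqref{e:twosided}.
\end{proof}

\begin{remark}
By Lemma \ref{l:elementary} b), no rate faster than exponential can occur. By Lemma \ref{l:elementary} a), no rate faster than linear can occur on an amenable group. The balls of $\Gamma_d$ satisfy the hypothesis of Theorem \ref{t:gromov}.
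\end{remark}

\subsection{Comparison of two Laplacians on the same graph}
If $b$ and $b'$ have the same support, the forms of $\Delta_b$ and $\Delta_{b'}$ are comparable. Their Hardy weights can nevertheless be very different.

\begin{theorem}\label{t:unstable}
There are a finitely presented group $\Gamma$ and two weighted Cayley graphs $(\Gamma,b)$ and $(\Gamma,b')$, with $\supp b=\supp b'$, such that $c(1+|x|)^{-2}$ is a Hardy weight for $b$, while $\ve(B_r)\leq Ce^{-cr}$ for $b'$.
\end{theorem}

\begin{proof}
Let $\Gamma:=\Z^d*\Gamma_d$, with the standard generators of both factors.

Let $b$ be $1$ on the generators of $\Z^d$ and $1/d$ on those of $\Gamma_d$. Then $(\Gamma,b)$ is a star whose subgroup $Z$ is the free factor $\Z^d$. The first arm is $\Z*\Gamma_d$, with $\pi$ trivial on $\Gamma_d$, and the other arms are $(\Z,1,0)$. All of them are $4$-arms. Let $[x]$ be the sup norm of the image of $x$ in $\Z^d$. For $d$ large, Proposition \ref{p:transfer} a) applies with $D(r)=1+r$ and $\Lambda=1$.

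Let $b'$ be $1/d$ on the generators of $\Z^d$ and $1$ on those of $\Gamma_d$. Then $(\Gamma,b')$ is a star with $Z=\langle a_1,\dots,a_d\rangle\subset\Gamma_d$. The first arm is $\mathrm{BS}*\Z^d$, with $\pi$ trivial on $\Z^d$, and the other arms are $\mathrm{BS}$. All of them are $8$-arms. We have $|z|\leq Cd\log(1+|z|_\infty)$ on $Z$. For $d$ large, Proposition \ref{p:transfer} b) applies with $D(r)=e^r$ and $\Lambda=1$.
\end{proof}

\section{Weyl asymptotics below the essential spectrum}\label{s:weyl}

If $V\geq0$ tends to $0$ at infinity, the essential spectrum of $\Delta-V(\cdot)$ starts at $\lambda_0$. We denote by $\mu_1\leq\mu_2\leq\dots$ its eigenvalues below $\lambda_0$. In the Weyl asymptotics of \cite{BG}, eigenvalues are compared with those of a multiplication operator. Here the natural comparison is between $\lambda_0-\mu_n$ and the $n$-th largest value $V_n$ of $V$. Let $\mathfrak h:=\lim_rr^{-1}\log|B_r|$. This number is positive when $\Gamma$ is non-amenable.

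\begin{theorem}\label{t:weyl}
For every $\alpha_c\in[2,\infty]$ there is a simple Cayley graph on which the following holds for $V(x):=(1+|x|)^{-\alpha}$.
\begin{enumerate}[{\rm a)}]
\item If $\alpha>\alpha_c$, then $\Delta-V(\cdot)$ has finitely many eigenvalues below $\lambda_0$.
\item If $0<\alpha<\alpha_c$, then it has infinitely many, and
\[
\lambda_0-\mu_n\sim V_n\sim\Big(\frac{\mathfrak h}{\log n}\Big)^\alpha\qquad\text{as }n\to\infty .
\]
\end{enumerate}
For $\alpha_c=\infty$ one can take $\Gamma_d$. On this graph, $\Delta-e^{-\gamma|\cdot|}$ also has infinitely many eigenvalues below $\lambda_0$ when $\gamma>0$ is small.
\end{theorem}

\begin{proof}
Apply Theorem \ref{t:hardy} with $D(r)=(1+r)^{\alpha_c/2}$, or with $D(r)=e^r$ if $\alpha_c=\infty$. If $\alpha>\alpha_c$, then $V$ is smaller than a Hardy weight outside a finite set. So $\Delta-\lambda_0-V(\cdot)$ is bounded from below by an operator of finite rank. This gives a).

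Let $\alpha<\alpha_c$, and let $\Nr(R)$ be the number of eigenvalues below $\lambda_0-R^{-\alpha}$. Since $\Delta\geq\lambda_0$, the min-max principle gives $\Nr(R)\leq|B_R|$.

For the lower bound, fix $\delta\in(0,1/4)$. Choose a maximal subset of $B_{(1-2\delta)R}$ whose points are at mutual distance greater than $2\delta R+2$. It has at least $|B_{(1-2\delta)R}|/|B_{2\delta R+2}|$ points. Translate the ground state of $B_{\delta R}$ to each of them. The supports of these functions lie in $B_{(1-\delta)R}$ and are at mutual distance at least $2$. So the functions are orthogonal, both in $\ell^2$ and for the form of $\Delta-V(\cdot)$. By \eqref{e:twosided}, $\ve(B_{\delta R})=o(R^{-\alpha})$. For large $R$, their Rayleigh quotients are therefore at most
\[
\lambda_0+\ve(B_{\delta R})-\big(1+(1-\delta)R\big)^{-\alpha}<\lambda_0-R^{-\alpha}.
\]
Hence $\liminf_RR^{-1}\log\Nr(R)\geq(1-4\delta)\mathfrak h$. Letting $\delta\to0$, we obtain $\log\Nr(R)\sim\mathfrak hR\sim\log|B_R|$. Inverting these relations gives b).

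On $\Gamma_d$ we have $\ve(B_r)\leq Ce^{-cr}$. Take balls of radius $r_j:=4^j$ centered at distance $2r_j$ from $e$. They are at mutual distance at least $2$. On the $j$-th ball, the potential is at least $e^{-3\gamma r_j}$. If $3\gamma<c$, this exceeds $\ve(B_{r_j})$ for large $j$. The min-max principle gives the last claim.
\end{proof}

\appendix
\section{Green functions on the lattice}\label{s:green}

\begin{proof}[Proof of Lemma \ref{l:green}]
Let $(\xi_t)_{t\geq0}$ be the walk on $\Z^d$ generated by $-\Lc$ and started at $0$. Let $h_t$ be the law of $\xi_t$, so that $G=\int_0^\infty h_t\,dt$. The coordinates of $\xi_t$ are independent. The symbol of each of them is at least $2-2\cos\vartheta$. So a coordinate takes any given value with probability at most
\[
\frac1{2\pi}\int_0^{2\pi}e^{-t(2-2\cos\vartheta)}\,d\vartheta\leq\frac1{2\pi}\int_0^{2\pi}\frac{d\vartheta}{1+2t-2t\cos\vartheta}=(1+4t)^{-1/2}.
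\]
Next, $|\xi_t|_1$ is at most the sum of the lengths of the jumps up to time $t$. This sum is a compound Poisson variable. Since $\|F_i\|_*\leq1$, its cumulants of orders $1,\dots,2p$ are at most $3dt$. Hence
\[
\E(1+|\xi_t|_1)^{2p}\leq C(1+dt)^{2p}.
\]

Set $\psi(t):=(1+dt)^p(1+4t)^{-(d-1)/4}$. By independence,
\begin{equation}\label{e:first}
\sum_nh_t(n,0)(1+|n|)^{2p}\leq C\psi(t)^2 .
\end{equation}
We also have $\sum_nh_t(n,y)\leq(1+4t)^{-(d-1)/2}$ for every $y$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{e:second}
\sum_y\Big(\sum_nh_t(n,y)(1+|n|+|y|_1)^p\Big)^2\leq C\psi(t)^2 .
\end{equation}
Let $q:=p+2$ and $d\geq8q$. By Bernoulli's inequality,
\[
(1+4t)^{(d-1)/4}\geq(1+4t)^{d/8}\geq\Big(1+\frac{dt}{2q}\Big)^q .
\]
So $\psi(t)\leq C(1+dt)^{-2}$, and the integrals of $\psi$ and $\psi^2$ over $(0,\infty)$ are at most $C/d$. The first estimate follows by integrating \eqref{e:first}. The second follows from \eqref{e:second} and Minkowski's integral inequality.

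Finally, for fixed $t$, the kernel $h_t$ is an exponential in the Banach algebra $\ell^1(\Z^d)$, so it depends continuously on $F$. The continuity of $g_i$ follows from \eqref{e:first} by dominated convergence.
\end{proof}

\end{document}
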